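\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=26mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\FPS}{\mathbb A}
\newcommand{\Ann}{\mathsf A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
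\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\CR}{CR}
\DeclareMathOperator{\Net}{Net}
\DeclareMathOperator{\Cover}{Cover}
\setlist[enumerate]{label=\textnormal{(\roman*)},leftmargin=2.2em,itemsep=2pt,topsep=4pt}

\title{The emergence of giant components in fractal Gaussian networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Sample points with intensity $n$ from a planar Gaussian multiplicative chaos
of strength $\gamma\in(0,2)$, and join those at distance at most $r$.  We
determine the scaling limit of the connected components.  Components of linear
size appear when $t=nr^{2+\gamma^2/2}$ is of order one.  In this window the
partition into components converges in probability to a partition into
excursion clusters of the underlying field, and the component sizes converge
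to chaos masses.  For a zero-boundary Gaussian free field, the vertices
connected to the boundary converge to a first passage set.  Their expected
proportion tends to $(1-t_c^2/t^2)_+$ in every bounded simply connected
domain, where $t_c$ depends only on $\gamma$.  The main step shows that the
field takes a deterministic value on the boundary of a large component.
\end{abstract}

\section{Introduction}
\label{sec:intro}

A fractal Gaussian network is a geometric graph whose vertices are drawn from
a Gaussian multiplicative chaos.  Ghosh, Balasubramanian and Yang proposed the
model and studied its motif counts \cite{FGN}.  Cai found the limits of edge
and degree statistics in a single environment and used them to estimate the
strength of the chaos \cite{Cai}.  These results describe the neighborhood of
a vertex.  They leave open the first global question about a random graph:
when do components of linear size appear, and how large are they?  For uniform
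points the answer comes from continuum percolation \cite{Penrose}, which
extends to Cox processes with short-range dependence \cite{HJC}.  A chaos
measure fluctuates on every scale, so that theory does not apply.

We answer the question in the plane, for the hard connection rule of
\cite{FGN} and every subcritical chaos.  The transition has a conformally
invariant scaling limit and an explicit order parameter.  The limiting objects
are the first passage sets and excursion clusters of the Gaussian free field
(GFF).  Aru, Lupu and Sep\'ulveda constructed them and obtained them as limits
on metric graphs \cite{ALS1,ALS2,ALS3}, where the field equals the threshold
exactly on the boundary of a cluster.  Without that property one needs a
height-gap theorem, such as those for contour lines of the discrete GFF
\cite{SS09} and of convex gradient fields \cite{Miller}.  Crossing estimates
on the lattice appear in \cite{DWW,FangXu}.  In a network, connections are
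decided by Poisson points, the field obeys no pointwise constraint along the
boundary of a component, and occupied and vacant regions play different roles.
We show that the field nevertheless has a deterministic boundary value there.

\subsection{The network}

Fix $0<\gamma<2$ and put $\nu=\gamma^2/2$.  Every GFF is normalized to have
covariance $\log(1/|x-y|)+O(1)$ near the diagonal.  Write $B(x,s)$ for an open
disc and $h_s(x)$ for the average of $h$ over its boundary.  The chaos measure
is
\begin{equation}
 \mu_h(\dd x)=\lim_{s\downarrow0}s^{\nu}e^{\gamma h_s(x)}\dd x;
 \label{eq:gmc}
\end{equation}
see \cite{DS,RV}.  The normalization in \cite{Cai} differs by a deterministic
factor, which can be absorbed into $h$ when it is smooth.

The network has as vertices a Poisson process of intensity $n\mu_h$ in the
domain of $h$.  Two vertices are adjacent when their distance is at most
$r=r_n$.  Let $N_n$ be the number of vertices, and set
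\begin{equation}
 t=nr^{2+\nu}.
 \label{eq:window}
\end{equation}

\subsection{The phase transition}

Let $h$ be a zero-boundary GFF in a bounded simply connected domain $U$.  For
$a\ge0$, its first passage set $\FPS_{-a}$ is, informally, the set of points
joined to $\partial U$ by a path on which $h\ge-a$.  The definition is
recalled in Section~\ref{subsec:fps}.  It is a conformally invariant function
of $h$, and $\FPS_0=\partial U$.  Let $\mathcal V_{n,\eta}$ be the set of
vertices whose component comes within distance $\eta$ of $\partial U$.

\begin{theorem}
\label{thm:transition}
There is $t_c\in(0,\infty)$, depending only on $\gamma$, with the following
property.  Fix $t>0$ in \eqref{eq:window}, and put
$a=\gamma^{-1}\log_+(t/t_c)$.  As $n\to\infty$ and then $\eta\to0$,
\begin{equation}
 \mathcal V_{n,\eta}\cup\partial U\longrightarrow\FPS_{-a}
 \quad\text{in Hausdorff distance},\qquad
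 \frac{|\mathcal V_{n,\eta}|}{n}\longrightarrow\mu_h(\FPS_{-a}),
 \label{eq:main-fps}
\end{equation}
both in probability.  Moreover,
\begin{equation}
 \frac{\EE|\mathcal V_{n,\eta}|}{\EE N_n}\longrightarrow
 \Bigl(1-\frac{t_c^2}{t^2}\Bigr)_+ .
 \label{eq:main-theta}
\end{equation}
\end{theorem}

In such iterated limits we take the upper limit of the error in $n$, and then
let $\eta\to0$.  The domain does not enter \eqref{eq:main-theta}, and $\gamma$
enters only through $t_c$.

\subsection{All macroscopic components}

The field $h$ determines a nested conformal loop ensemble $\mathrm{CLE}_4$.
Its loops carry labels in $\pi\Z$: the boundary has label $0$, and the label
of a loop differs from that of its parent by $\pm\pi$.  Take a loop of label
$\pi$ whose parent has label $0$.  From the closed region it encloses, remove
the interiors of all loops of label $0$ inside it.  The resulting compact set
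is a \emph{positive cluster}.  The positive clusters and their negative
counterparts are distributed as the clusters of the critical Brownian loop
soup \cite{ALS2,ALS3}.

Let $D=(0,1)^2$ and suppose $\overline D\subset U$.  A continuum is a compact
connected set.  Write $x\sim_hy$ if $x$ and $y$ lie on a continuum contained
in $\cK\cap D$ for some positive cluster $\cK$.  Let $X$ be any random
distribution on $D$ whose law is absolutely continuous with respect to that of
$h|_D$.  One example is the centered Gaussian field with covariance
$\log(R/|x-y|)$, for $R$ large.

\begin{theorem}
\label{thm:components}
\begin{enumerate}
\item Up to $\mu_h\otimes\mu_h$-null sets, the relation $\sim_h$ is a
measurable function of $h|_D$ that does not depend on $U$.  It is therefore
defined for $X+b$, for every constant $b$.
\item Fix $t>0$, put $b=\gamma^{-1}\log(t/t_c)$, and consider the network of
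$X$ in $D$.  The proportion of vertex pairs on which graph connectivity and
$\sim_{X+b}$ disagree tends to zero in probability.
\item Let $L_1\ge L_2\ge\cdots$ be the component sizes of this network, and
let $m_1\ge m_2\ge\cdots$ be the $\mu_X$-masses of the classes of
$\sim_{X+b}$.  Then
\begin{equation}
 \sum_im_i=\mu_X(D),\qquad
 \sum_i\Bigl|\frac{L_i}n-m_i\Bigr|\longrightarrow0
 \quad\text{in probability}.
 \label{eq:main-sizes}
\end{equation}
\end{enumerate}
\end{theorem}

\begin{corollary}
\label{cor:threshold}
For the network of $X$ in $D$, the ratio $L_1/N_n$ tends in probability to $0$
if $nr_n^{2+\nu}\to0$, and to $1$ if $nr_n^{2+\nu}\to\infty$.
\end{corollary}

The radius $r_n=cn^{-1/2}$ used in \cite{FGN,Cai} lies below the window by a
power of $n$.  For such fields $X$ there is thus no giant component at that
radius, whatever the value of $c$.  This also holds for the Gaussian
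connection rule, whose edges are shorter than $r_n\log n$ with high
probability.  We do not treat the Gaussian rule inside the window, and we do
not compute $t_c$.

\subsection{The boundary value of a component}
\label{subsec:height}

Rescale space so that $r=1$.  Under $\PP$, let $h$ be a whole-plane GFF
normalized by $h_R(0)=0$, where $R$ is large.  Given $h$, let $\mathcal N$ be
a Poisson process of marked points $(x,m)\in\R^2\times\R$ with intensity
$\mu_h(\dd x)\,\gamma e^{-\gamma m}\dd m$, and put $\omega=(h,\mathcal N)$.
The points with mark at least $v$ have intensity $e^{-\gamma v}\mu_h$.  Since
$\mu_{h(r\cdot)}(E)=r^{-2-\nu}\mu_h(rE)$, the level $v$ corresponds to
$t=e^{-\gamma v}$.  The \emph{occupied set} $\cO_v$ is the union of the closed
discs of radius $1/2$ about these points.  Its components correspond to those
of the network.

An \emph{exploration} consists of a length $d$, a closed connected seed $S$ of
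diameter at least $d$, a closed set $V$ with $V\setminus S\subset B(0,R/2)$,
and a point $z$ at distance at least $3d$ from $S\cup V^c$.  Its
\emph{cluster} $\cC$ is the component of $S$ in $S\cup(\cO_v\cap V)$.  Let $W$
be a Brownian motion from $z$ and let $\rho$ be uniform on $[d,2d]$, with
$\omega,W,\rho$ independent.  Define
\begin{equation}
 \begin{aligned}
 \tau_s&=\text{first time at which }\dist(W,\cC)\le s,\qquad \tau=\tau_3,\\
 \sigma&=\text{first time at which }\dist(W,S\cup V^c)\le\rho.
 \end{aligned}
 \label{eq:times}
\end{equation}
For a constant $u$, put
\begin{equation}
 \xi=\bigl(h_1(W_\tau)-v-u\bigr)\one\{0<\tau<\sigma\}.
 \label{eq:xi}
\end{equation}

\begin{theorem}
\label{thm:height}
There is $u\in\R$, depending only on $\gamma$, such that for every fixed $v$
and every sequence of explorations with $R\to\infty$ and $d/R$ fixed,
\begin{equation}
 \EE\bigl|\EE[\xi\mid\omega]\bigr|\longrightarrow0.
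 \label{eq:main-height}
\end{equation}
\end{theorem}

The critical value is $t_c=e^{\gamma u}$.  The proof uses the martingale
obtained by conditioning $\xi$ on the path of $W$.  It is bounded in $L^2$, so
it is nearly constant across most scales.  We construct a local pattern that
fixes its value, and show that $W$ visits such a pattern in any sufficiently
long list of scales.  This replaces the coupling argument of \cite{SS09}.

Several steps adapt known ideas.  The modification at the first good scale in
Lemma~\ref{lem:first-good} is in the spirit of \cite{DCGRS}, and the covering
by good annuli is in that of \cite{GM}.  The merging count in
Lemma~\ref{lem:number} is a relative of the argument of Burton and Keane
\cite{BK}.  Lemma~\ref{lem:insertion} is a pattern theorem in the sense of
Kesten \cite{Kesten}.  The identification of the limit follows the strategy of
\cite{ALS2}.

\section{Preliminaries}
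\label{sec:prelim}

Constants $c,C$ may depend on $\gamma$ and $d/R$.  They do not depend on $R$,
$v$, or the other data of an exploration.  Write $\Ann(x;s,s')$ for a closed
annulus.  A closed set \emph{crosses} it if it contains a continuum in the
annulus joining the two boundary circles.  If it does not, its complement
contains a \emph{circuit}, that is, a Jordan curve separating these circles.
We often use that a continuum which leaves a closed set contains, through each
of its points in that set, a subcontinuum of the set reaching its boundary.

\subsection{Shifts and shape events}

For smooth $g$, let $\omega+g$ have field $h+g$ and marked points
$(x,m+g(x))$.  Given $h$, these points form the Poisson process associated
with $h+g$.  Put $\ip fg=(2\pi)^{-1}\int\nabla f\cdot\nabla g$ and
$\|g\|^2=\ip gg$; both are scale invariant.  For
$g\in C_c^\infty(B(0,R))$, the Cameron--Martin formula reads
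\begin{equation}
 \EE\Phi(\omega+g)=\EE\bigl[\Phi(\omega)e^{\ip hg-\|g\|^2/2}\bigr].
 \label{eq:cm}
\end{equation}
Hence, for every event $F$,
\begin{align}
 \PP\bigl(\omega+g\in F,\ |\ip hg|\le M\bigr)&\le e^{M+\|g\|^2/2}\,\PP(F),
 \label{eq:cm-linear}\\
 \PP(\omega+g\in F)&\le e^{\|g\|^2/2}\,\PP(F)^{1/2}.
 \label{eq:cm-root}
\end{align}

A \emph{shape event} of a set $O$ is an event determined by $\omega$ in $O$
and unchanged when a constant is added to $\omega$.  Its probability does not
depend on $R$ and is preserved by Euclidean motions.

\begin{lemma}
\label{lem:comparison}
\begin{enumerate}
\item Let $F$ be a shape event of $B(x,\ell/4)$, with
$B(x,\ell)\subset B(0,R)$.  If the harmonic extension of $h$ into $B(x,\ell)$
oscillates by at most $M\ge1$ on $B(x,\ell/2)$, then
$\PP(F\mid\omega\text{ outside }B(x,\ell))\le e^{CM^2}\PP(F)^{1/2}$.
\item Let $\PP'$ be obtained from a zero-boundary GFF in $U$ plus a fixed
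smooth function, by dilating space by $1/r$.  Let $R$ be a large fixed
multiple of $1/r$.  For events determined in the dilation of a fixed compact
subset of $U$, one has $\PP'(F)\le C\PP(F)^{1/2}$, with $C$ independent of $r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Under $\PP$, the field in the disc, or in the dilation of $U$, is a
zero-boundary GFF plus an independent harmonic function.  With probability at
least $1/2$, this function has bounded oscillation on $B(x,\ell/2)$ in (i),
and is bounded on a slightly larger compact set in (ii).  Multiply its
difference from the given function by a cutoff, subtracting a constant first
in (i).  Apply \eqref{eq:cm-root} to the zero-boundary field, and average.
\end{proof}

\begin{proposition}
\label{prop:holder}
Let $(Z_1,\dots,Z_k)$ be a centered Gaussian vector, written in blocks, with
covariance $(T_{ij})\le p\operatorname{diag}(T_{11},\dots,T_{kk})$.  Then
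$\EE\prod_if_i(Z_i)\le\prod_i(\EE f_i(Z_i)^p)^{1/p}$ for all $f_i\ge0$.
\end{proposition}
\noindent\emph{Source.} \cite[Theorem~1]{CDP}.

\begin{lemma}
\label{lem:independence}
There is an absolute constant $p$ such that the following holds.  Let
$O_1,\dots,O_k$ be disjoint, each a disc or an annulus with ratio of radii at
least $2$, and let $F_i$ be a shape event of $O_i$.  Then
$\PP(\bigcap_iF_i)\le\prod_i\PP(F_i)^{1/p}$.
\end{lemma}

\begin{proof}
Let $P_i$ be the orthogonal projection of the Dirichlet space that corresponds
to $h|_{O_i}$ modulo constants.  Then $\|P_ig\|^2$ is the least energy of an
extension of $g|_{O_i}$.  By reflection and the Poincar\'e inequality it is at
most $C\int_{O_i}|\nabla g|^2$.  Thus $\sum_iP_i\le p\,\mathrm{Id}$, which is
the covariance condition of Proposition~\ref{prop:holder}.  That proposition
extends to infinite blocks by martingale convergence.  Given $h$ the $F_i$ are
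independent, so we apply it to $f_i=\PP(F_i\mid h)\le1$.
\end{proof}

\subsection{Stopping sets and Brownian motion}

The Beurling estimate \cite{Lawler} states that a Brownian motion started
within distance $s$ of a continuum of diameter at least $s'$ travels distance
$s'$ without hitting it with probability at most $C(s/s')^{1/2}$.  If $s$ and
$s'$ are comparable, it hits the continuum before moving $2s+s'$ with
probability at least $c$.

The event that the closed $1$-neighborhood of $\cC$ lies in an open set is
determined by $\omega$ in that set.  Let $\cF$ be generated by $\cC$ and by
$\omega$ on this neighborhood.  By the strong Markov property
\cite[Section~3]{SS13}, given $\cF$ the field in the rest of $B(0,R)$ is a
harmonic function plus a zero-boundary GFF.  Its conditional mean $H$ is
harmonic there.  Optional stopping gives
\begin{equation}
 \EE[h_1(z)\mid\cF]=\EE[h_1(W_\tau)\one\{\tau<\sigma\}\mid\cF]
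   +\EE[H(W_\sigma)\one\{\sigma<\tau\}\mid\cF].
 \label{eq:stopping}
\end{equation}
The event $\tau=\sigma$ is null because $\rho$ has a density.  This identity
and the next lemma also hold for a zero-boundary field, and when the cluster
is built from $\omega+g$.

\begin{lemma}
\label{lem:exit}
With an absolute constant $C$, and a supremum over possible values of
$W_\sigma$,
\[
 \EE[H(W_\sigma)^2;\sigma<\tau]\le C\Bigl(1+\sup_w\Var h_{d/10}(w)\Bigr).
\]
\end{lemma}

\begin{proof}
Put $\ell=\min\{d/10,\dist(W_\sigma,\cC)/3\}$.  On $\{\sigma<\tau\}$,
$H(W_\sigma)$ is the conditional mean of $h_\ell(W_\sigma)$ given
$\cF,W,\rho$.  The point $W_\sigma$ is independent of $h$, and circle averages
are Brownian in logarithmic scale.  Hence
$\sup_{s\le d/10}|h_s(W_\sigma)|/\log(d/s)$ has a squared $L^4$ norm bounded
by the right side above.

It remains to bound the moments of $\log(d/\ell)$ on $\{\sigma<\tau\}$.  Given
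$\omega$ and $W$, the values of $\rho$ with
$\tau_{\epsilon d}\le\sigma<\tau$ have measure at most
$\diam W[\tau_{\epsilon d},\tau]$.  By the Beurling estimate, this event has
probability at most $C\epsilon^{1/2}$.
\end{proof}

\subsection{First passage sets and loops}
\label{subsec:fps}

Let $h$ be a zero-boundary GFF in $U$.  A random closed set $A$ is
\emph{local} if there is a random distribution $h_A$, harmonic off $A$, such
that given $(A,h_A)$ the difference $h-h_A$ is a zero-boundary GFF in
$U\setminus A$.  Write $\CR$ for conformal radius.

\begin{proposition}
\label{prop:fps}
For $a\ge0$ there is a connected local set $\FPS_{-a}\supset\partial U$ for
which $h_A+a$ is a positive measure vanishing off $A$.  Every such set agrees
with it almost surely, so it is a function of $h$.  For $x\in U$, the variable
$\log\CR(x,U)-\log\CR(x,U\setminus\FPS_{-a})$ is distributed as the hitting
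time of $-a$ by a standard Brownian motion.
\end{proposition}
\noindent\emph{Source.} \cite[Theorem~4.3]{ALS1}; see also \cite{APS}.

\begin{proposition}
\label{prop:cle}
\begin{enumerate}
\item The loops of the nested $\mathrm{CLE}_4$ of $h$ are disjoint Jordan
curves in $U$.  Inside any one of them, only finitely many exceed a given
diameter.  Given the loops and labels up to some generation, the field inside
a loop of that generation is a zero-boundary GFF plus its label.
\item A positive cluster is the set $\FPS_{-\pi}$ of the field $h-\pi$ inside
its outer loop.
\item Remove from $U$ a deterministic slit attached to the boundary, together
with the outermost loops that meet it and their interiors.  Given the removed
set, the field in each remaining component is a zero-boundary GFF.
\item Almost surely, $\mu_h$-almost every point is surrounded by loops of all
generations, whose labels tend to $+\infty$.
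\end{enumerate}
\end{proposition}
\noindent\emph{Source.} This is the Miller--Sheffield coupling; see
\cite{ASW,ALS1}.  Part (iii) is the restriction property of \cite{SW} in this
coupling.  Part (iv) follows from \cite{APS}: around a $\mu_h$-typical point,
the labels form a random walk whose steps $\pm\pi$ have weights
$e^{\pm\gamma\pi}$.

\section{Crossing estimates}
\label{sec:crossing}

\subsection{A logarithmic bound}

Define the upper semicontinuous functions
\[
 \phi^+(x)=\max\{m:(y,m)\in\mathcal N,\ |y-x|\le\tfrac12\},\qquad
 \phi^-(x)=-\max\{m:(y,m)\in\mathcal N,\ |y-x|<\tfrac12\}.
\]
Then $\cO_v=\{\phi^+\ge v\}$ and $\phi^++\phi^-\ge0$.  The variable
\begin{equation}
 \Xi_x=\max_\pm\sup_{y,y'\in B(x,5)}|\phi^\pm(y)\mp h_1(y')|
 \label{eq:noise}
\end{equation}
has exponential tails.  Indeed, the largest mark in a disc $B$ equals
$\gamma^{-1}\log\mu_h(B)$ plus a scaled Gumbel variable, and
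$e^{-\gamma h_1(x)}\mu_h(B)$ has finite moments of orders $\pm1$ \cite{RV}.
Finitely many discs bound $\phi^\pm$ on $B(x,5)$ from both sides, and the
oscillation of $h_1$ there has Gaussian tails.

Given $x,s,M$, call a Jordan curve \emph{low} if $\phi^+<h_s(x)+M$ on it, and
\emph{high} if $\phi^-<-h_s(x)+M$ on it.  A low curve is vacant at levels
$v\ge h_s(x)+M$.  A high curve is occupied at levels $v\le h_s(x)-M$.  Set
\[
 q(s,M)=\max_\pm\PP\bigl(\{\phi^\pm\ge\pm h_s(0)+M\}
        \text{ crosses }\Ann(0;s,2s)\bigr).
\]
Except with probability $2q(s,M)$, this annulus contains both a low and a high
circuit.

\begin{lemma}
\label{lem:apriori}
There is $L$ such that, for $s\ge1$ and $M,m\ge0$,
\begin{equation}
 q(Ls,M+m)\le Ce^{-cm^2}+Cq(s,M)^8.
 \label{eq:recursion}
\end{equation}
Moreover, $q(s,C\log s)\le e^{-(\log s)^2}$ for $s\ge2$.
\end{lemma}

\begin{proof}
Choose $L$ so that $\Ann(0;1.1Ls,1.3Ls)$ contains $\lceil8p\rceil$ concentric
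circles spaced $10s$ apart.  Near each circle, a crossing of $\Ann(0;Ls,2Ls)$
crosses some $\Ann(y;s,2s)$ with $y\in s\Z^2$.  The corresponding discs
$B(y,4s)$ are disjoint, and there are boundedly many choices of centers.  The
differences $h_s(y)-h_{Ls}(0)$ have bounded variance.  A union bound and
Lemma~\ref{lem:independence} give \eqref{eq:recursion}.

Consequently there is $b_0$ such that $q(s,M)\le e^{-b}$ implies
$q(Ls,M+C\sqrt{b'})\le e^{-b'}$ whenever $b_0\le b\le b'\le4b$.  By
\eqref{eq:noise}, $q(s,M_0)\le e^{-b_0}$ for $1\le s\le L$ and some $M_0$.
Iterate $k$ times, keeping $b=b_0$ at first and multiplying it by four in each
of the last steps, until it reaches a large multiple of $k^2$.  The total
increase of $M$ is $O(k)$.
\end{proof}

\subsection{The environment seen from the Brownian motion}

Until the end of this section, clusters may be built from either
$\{\phi^+\ge v\}$ or $\{\phi^-\ge v\}$.  We write the proofs for the first
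choice.  For the second, replace $h$ and every shift by its negative, and
exchange low and high.

Fix a smooth $0\le\chi\le1$ that equals $1$ on $B(0,5)$ and is supported in
$B(0,6)$, and put $\chi_{x,\ell}=\chi((\cdot-x)/\ell)$.  Call $(x,\ell)$
\emph{$M$-good} if
\begin{enumerate}
\item $\Ann(x;2\ell,4\ell)$ contains a low and a high circuit for
$x,\ell,M$;
\item $|\ip h{\chi_{x,\ell}}|\le M$;
\item the harmonic extension of $h$ into $B(x,\ell)$ oscillates by at most $M$
on $B(x,\ell/2)$.
\end{enumerate}
This is a shape event of $\Ann(x;\ell/2,7\ell)$, and it is determined by
$\omega$ outside $B(x,\ell)$.  Its complement has probability
\begin{equation}
 \beta(\ell,M)\le2q(2\ell,M/2)+Ce^{-cM^2}.
 \label{eq:bad}
\end{equation}

For $1\le s\le d$, let $\mathcal X_s$ be the set of $x\in s\Z^2$ such that
$\dist(x,\cC)\le10s$, and $W$ enters $\overline B(x,s)$ before $\sigma$ and
before hitting $\cC$.  Let $F$ be a shape event of $B(0,30s)$ and $F_x$ its
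translate.  Put $\ell_k=30^{k+1}s$, and take any numbers $M_k\ge1$.

\begin{lemma}
\label{lem:first-good}
\begin{equation}
 \sum_x\PP(x\in\mathcal X_s,\ F_x)
 \le C\,\PP(F)^{1/2p}\sum_{k\ge1}900^ke^{CM_k^2}
      \prod_{1\le j<k}\beta(\ell_j,M_j)^{1/2p}.
 \label{eq:first-good}
\end{equation}
\end{lemma}

\begin{proof}
Call $k$ terminal for $x$ if $|x-z|\le7\ell_k$ or $10\ell_k\ge d$.  Decompose
according to the first $k$ such that $k$ is terminal or $(x,\ell_k)$ is
$M_k$-good.  Let $F_{x,k}$ be the event that $F_x$ holds and no
$(x,\ell_j)$ with $j<k$ is $M_j$-good.  It is a shape event of
$B(x,\ell_k/4)$, and Lemma~\ref{lem:independence} gives
\[
 \PP(F_{x,k})\le\PP(F)^{1/p}\prod_{j<k}\beta(\ell_j,M_j)^{1/p}.
\]
A given $k$ is terminal for at most $C900^k$ points of $s\Z^2\cap B(0,R)$.
The terminal terms therefore obey \eqref{eq:first-good}.

Suppose $k$ is not terminal, and write $\ell=\ell_k$ and $M=M_k$.  Only points
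with $\overline B(x,8\ell)\subset V\setminus S$ contribute.  Let $\cC^x$ be
the cluster computed with $V\setminus B(x,2\ell)$ in place of $V$.  Let $E_x$
be the event that $(x,\ell)$ is $M$-good, that $\cC^x$ meets
$\overline B(x,2\ell)$, and that $W$ reaches this disc without hitting
$\cC^x$.  The term we must bound is at most $\PP(E_x\cap F_{x,k})$.  Since
$E_x$ is determined by $W$ and by $\omega$ outside $B(x,\ell)$,
Lemma~\ref{lem:comparison} gives
\[
 \PP(E_x\cap F_{x,k})\le e^{CM^2}\PP(F_{x,k})^{1/2}\PP(E_x).
\]
It remains to prove $\sum_x\PP(E_x)\le Ce^{CM^2}900^k$.

On $E_x$ we have $v>h_\ell(x)-M$.  Otherwise the high circuit would be
occupied, would belong to $\cC^x$, and would be hit by $W$.  The low circuit
is therefore vacant in $\omega-2M\chi_{x,\ell}$.  The cluster of that
configuration is contained in $\cC^x$, and it still meets
$\overline B(x,7\ell)$.  By \eqref{eq:cm-linear},
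\[
 \PP(E_x)\le e^{CM^2}\,\PP\bigl(\dist(x,\cC)\le7\ell,\
     W\text{ enters }\overline B(x,2\ell)\text{ before hitting }\cC\bigr).
\]
Whenever $W$ is within $9\ell$ of $\cC$, it hits $\cC$ before moving $20\ell$
with probability at least $c$.  Hence the points $x$ satisfying the last event
are covered by a geometric number of discs of radius $22\ell$.  Their expected
number is at most $C(\ell/s)^2$.
\end{proof}

The cost $e^{CM_k^2}$ is paid at one scale, whereas the small probabilities
multiply over all smaller scales.  For this reason the logarithmic bound is
enough at $s=1$.

\begin{lemma}
\label{lem:moments}
For every $m\ge1$, $\ \EE[\,|h_1(W_\tau)-v|^m;\,0<\tau<\sigma]\le C_m$.
\end{lemma}

\begin{proof}
Take $s=1$ and $M_k=C_1k$ with $C_1$ large.  By Lemma~\ref{lem:apriori},
$\beta(\ell_j,M_j)\le Ce^{-cj^2}$.  The $k$th term of \eqref{eq:first-good} is
then at most $e^{Ck^2-ck^3}$, so the series converges.

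On $\{0<\tau<\sigma\}$, the point $x\in\Z^2$ nearest to $W_\tau$ belongs to
$\mathcal X_1$.  The segment from $W_\tau$ to a nearest point of $\cC$
contains both an occupied and a vacant point.  Hence
$|h_1(W_\tau)-v|\le\Xi_x$.  Apply \eqref{eq:first-good} to the events
$\{\Xi_0>y\}$.
\end{proof}

\subsection{Bounds uniform in the scale}

Let $\Net(x,s,\eta,M)$ be the event that every point of $B(x,20s)$ is
surrounded by a low curve and by a high curve for $x,s,M$, each of diameter at
most $\eta s$.  On this event, cover a continuum $P\subset B(x,20s)$ by the
interiors of finitely many such high curves, and keep the maximal ones.  Their
union is connected, lies within $\eta s$ of $P$, and meets every continuum of
diameter greater than $\eta s$ that meets $P$.  We call it a \emph{high chain
along $P$}.

\begin{lemma}
\label{lem:uniform}
\begin{enumerate}
\item $q(s,M)\le CM^{-8}$ for all $s\ge1$.  Consequently
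$\Net(x,s,\eta,M)$ fails with probability at most $C_\eta M^{-8}$ when
$\eta s\ge4$.
\item For $1\le s\le d$ and every shape event $F$ of $B(0,30s)$,
\begin{equation}
 \sum_x\PP(x\in\mathcal X_s,\ F_x)\le C\,\PP(F)^{1/2p}.
 \label{eq:rooted}
\end{equation}
\item For fixed $v$ and $s$, $\PP(\dist(z,\cC)\le s)\to0$ as $R\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Use the exploration with $R=10s$, $S=\{|y|\ge2s\}$, $V=\R^2$, $z=0$, $d=s/4$
and $v=M$.  On $\{\tau=0\}$ we have $h_1(0)\ge M-\Xi_0$, provided $s$ is
large.  Take expectations in \eqref{eq:stopping}, and apply
Lemmas~\ref{lem:exit} and \ref{lem:moments}:
\[
 0=\EE h_1(0)\ge M\,\PP(\tau<\sigma)-C.
\]
If $\cO_M$ crosses $\Ann(0;s,2s)$, then $\PP(\tau<\sigma\mid\omega)\ge c$.
Since $h_s(0)$ has bounded variance, $q(s,M)\le C/M$.  One application of
\eqref{eq:recursion} improves the power to eight.  Bounded $s$ is covered by
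\eqref{eq:noise}.  A union bound over finitely many annuli gives the statement
about $\Net$.

For (ii), take all $M_k$ equal to a constant so large that
$900\,\beta(\ell,M_k)^{1/2p}\le1/2$ for every $\ell$.

For (iii), fix a large $k$.  With probability close to one, some average
$h_{2^{-i}d}(z)$ with $i\le k$ is below $v-k^{1/3}$.  Except with probability
$Ck^{1-8/3}$, each annulus $\Ann(z;2^{-i}d,2^{1-i}d)$ contains a low circuit
with margin $k^{1/3}$.  One of these circuits is then vacant, and
$\dist(z,\cC)\ge2^{-k}d$.
\end{proof}

\section{Pivotal discs and the number of crossings}
\label{sec:pivotal}

\subsection{A bound on the total influence}

Fix $x$, a small $\delta$, and $s\ge\delta^{-2}$.  Let $\mathcal J$ be the
family of pairs $(y,\ell)$ with
\[
 \ell=30^k\delta^2s\le\delta s,\quad k\ge1,\qquad
 y\in\bigl(x+\tfrac{\ell}{100}\Z^2\bigr)\cap B(x,4s).
\]
For a constant $M_*$, let $\Cover(x,s,\delta)$ be the event that, for every
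$w\in\overline B(x,3s)$, some $M_*$-good pair in $\mathcal J$ satisfies
$B(w,\delta^2s)\subset B(y,\ell)$.

It suffices to consider $C\delta^{-4}$ points $w$.  For each of them, the
nearest centers at the $\lfloor\log_{30}(1/\delta)\rfloor$ scales give
disjoint annuli.  By Lemmas~\ref{lem:independence} and \ref{lem:uniform}, we
can therefore fix $M_*$ so that
\begin{equation}
 \PP\bigl(\Cover(x,s,\delta)^c\bigr)\le C\delta.
 \label{eq:cover}
\end{equation}
From now on, good means $M_*$-good, and we write
$\omega^{y,\ell}=\omega+2M_*\chi_{y,\ell}$.  Suppose $(y,\ell)$ is good and
$\cO_v$ crosses $\Ann(y;2\ell,4\ell)$.  The crossing meets the low circuit, so
$v<h_\ell(y)+M_*$.  Hence the high circuit is occupied in $\omega^{y,\ell}$,
and it joins all occupied crossings of the annulus.

Let $0\le f\le1$ be smooth with compact support in $B(0,R)$.  Let
$0\le\Phi\le1$ be a function of $\omega$, and possibly of $W$ and $\rho$.
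Assume that $\Phi(\omega+g)\le\Phi(\omega)$ for every smooth $g\ge0$ supported
in the support of $f$.  Define
\[
 \Sigma(\Phi)=\sum_{(y,\ell)}
   \bigl(\Phi(\omega)-\Phi(\omega^{y,\ell})\bigr),
\]
where the sum is over good pairs in $\mathcal J$ with $f=1$ on $B(y,6\ell)$.

\begin{lemma}
\label{lem:pivotal}
$\EE\Sigma(\Phi)\le C\log(1/\delta)\,\EE\bigl[\Phi\,|\ip hf|\bigr]$.
\end{lemma}

\begin{proof}
By \eqref{eq:cm}, the linear functional $\mathcal D(g)=-\EE[\Phi\ip hg]$ is
minus the derivative of $\EE\Phi(\omega+bg)$ at $b=0$.  It is therefore
nonnegative for $g\ge0$ supported in the support of $f$.  The functions
$\chi_{y,\ell}$ that can occur sum to at most $C\log(1/\delta)f$.  Hence
\[
 \sum_{(y,\ell)}\mathcal D(\chi_{y,\ell})\le C\log(1/\delta)\,\mathcal D(f).
\]

Fix $g=\chi_{y,\ell}$, and put $Z=\ip hg/\|g\|^2$ and $\omega^\perp=\omega-Zg$.
Then $Z$ is independent of $\omega^\perp$ and has a fixed Gaussian density
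$\varphi$.  The function $\Psi(b)=\Phi(\omega^\perp+bg)$ is nonincreasing.
Integration by parts gives
$\mathcal D(g)=\EE\int\varphi(b)\,(-\mathrm d\Psi(b))$.  If $(y,\ell)$ is
good, then $|Z|\le C$, and so
\[
 \Phi(\omega)-\Phi(\omega^{y,\ell})=\Psi(Z)-\Psi(Z+2M_*)
 \le C\int\varphi(b)\,(-\mathrm d\Psi(b)).
\]
Take expectations and sum.
\end{proof}

\subsection{Tightness of the number of crossing components}

Let $\mathsf N_v(s)$ be the number of components of $\cO_v\cap\Ann(0;s,2s)$
that cross this annulus, and put $I(s)=\int(\mathsf N_v(s)-1)_+\dd v$.

\begin{lemma}
\label{lem:number}
The family $(I(s))_{s\ge2}$ is tight.  For fixed $v$, the number of crossing
components of an annulus $\Ann(x;s,2s)\subset B(0,R/2)$ is also tight.
\end{lemma}

\begin{proof}
Fix a small $\epsilon$, suppose that $\PP(I(s)>Q)\le\epsilon$, and put
$s'=Ls$.  Let $\mathsf N^0_v$ count the crossing components of the inner
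annulus $\Ann(0;s',1.4s')$, and put $I^0=\int(\mathsf N^0_v-1)_+\dd v$.  Note
that $\mathsf N_v(s')\le\mathsf N_v^0$.  By Lemma~\ref{lem:uniform}, there is
$M=M(\epsilon)$ such that, except with probability $\epsilon/4$,
$\mathsf N^0_v\le1$ whenever $|v-h_{s'}(0)|>M$.

Each circle in the proof of Lemma~\ref{lem:apriori} is covered by boundedly
many discs $B(y,s)$, and $\mathsf N^0_v$ is at most the sum of the crossing
numbers of the annuli $\Ann(y;s,2s)$.  The probability that every circle has a
center whose integral exceeds $Q$ is at most $C\epsilon^8\le\epsilon/4$.
Outside the two exceptional events,
\begin{equation}
 I^0\le C(Q+M).
 \label{eq:inner-count}
\end{equation}

Let $\Phi_v$ be the number of components of $\cO_v\cap\Ann(0;s',2s')$ that
contain a crossing of the inner annulus, and set
\[
 \Phi=\frac1{1+I^0}\int(\Phi_v-1)_+\dd v\in[0,1].
\]
Let $f$ equal $1$ on $\Ann(0;1.6s',1.9s')$ and vanish outside
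$\Ann(0;1.5s',2s')$.  A positive shift in the support of $f$ leaves the inner
annulus unchanged and can only merge the counted components.  Thus
Lemma~\ref{lem:pivotal} applies at scale $s'$.

Take $c/\delta$ concentric circles, $3\delta s'$ apart, in
$\Ann(0;1.7s',1.8s')$.  On $\Cover(0,s',\delta)$, each is covered by good
discs $B(y,\ell)$, and different circles use different discs.  If $k$ of the
$\mathsf N_v(s')$ crossing components meet a good disc, then passing to
$\omega^{y,\ell}$ lowers $\Phi_v$ by at least $k-1$.  Every crossing component
meets every circle.  Therefore
\[
 \Sigma(\Phi)\ge\frac c{\delta(1+I^0)}
     \int\bigl(\mathsf N_v(s')-|\mathcal J|\bigr)_+\dd v,
\]
where $|\mathcal J|$ depends only on $\delta$.  On the other hand,
$\EE\Sigma(\Phi)\le C\log(1/\delta)$.  For small $\delta$, Markov's inequality
and \eqref{eq:cover} give, outside a further event of probability
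$\epsilon/2$,
\[
 I(s')\le\sqrt\delta\,(1+I^0)+2M|\mathcal J|.
\]
Together with \eqref{eq:inner-count}, this yields
$\PP(I(Ls)>Q/2+C_\epsilon)\le\epsilon$ for $s\ge s_0(\epsilon)$.  For
$s\le Ls_0$ we have $\mathsf N_v(s)\le Cs^2$, because distinct crossing
components contain disjoint discs of radius $1/2$.  Induction over scales
proves the first assertion.

For $0\le b\le1$, shift by $b$ times a cutoff equal to $1$ on $B(0,2R/3)$.
By \eqref{eq:cm-root}, the crossing numbers of $\Ann(x;s,2s)$ satisfy
$\PP(\mathsf N_v>k)^2\le C\PP(\mathsf N_{v+b}>k)$.  Integration over $b$ gives
the second assertion.
\end{proof}

\section{Patterns and the boundary value}
\label{sec:patterns}

\subsection{A pattern that fixes the value}

Let $\lambda$ be large and $200\le\alpha\le250$.  Let $K_\alpha$ be the set of
points of $\overline B(0,100\lambda)$ that are joined to
$\partial B(0,\alpha\lambda)$ in $\cO_v$.  Run a Brownian motion from $0$
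until the first time $\tau^*$ at which it is within distance $3$ of
$K_\alpha$, and write $\mathrm E_0$ for expectation over this path alone.  Fix
a Lipschitz function $0\le\psi_0\le1$ equal to $1$ on $[0,50]$ and to $0$ on
$[90,\infty)$.  Define
\begin{equation}
 \psi=\psi_0\Bigl(\max_{[0,\tau^*]}|W|/\lambda\Bigr),\qquad
 Y=\frac{\mathrm E_0[(h_1(W_{\tau^*})-v)\psi]}{\mathrm E_0\psi}.
 \label{eq:local-value}
\end{equation}
For constants $u$, $\theta\in(0,1]$ and $\epsilon>0$, consider the following
conditions.  Segments are taken on the first coordinate axis.
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item No occupied continuum of diameter at least $\lambda$ meets the
$10\lambda$-neighborhood of $[0,400\lambda]$.
\item $K_\alpha$ meets $B(0,20\lambda)$ and avoids $B(0,10\lambda)$.
\item $K_\alpha=K_{\alpha+\theta}$.
\item $|Y-u|\le\epsilon$.
\end{enumerate}
Condition (b) implies $\mathrm E_0\psi\ge c$.  Condition (a) provides a
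corridor for the Brownian motion.  Condition (c) allows all of $K_\alpha$ to
be connected to a cluster without any change inside $B(0,\alpha\lambda)$.

\begin{lemma}
\label{lem:prepared}
There are $u,\alpha,\theta$ and a sequence of \emph{admissible} scales
$\lambda\to\infty$ with the following property.  For every $\epsilon>0$ there
is $c_\epsilon>0$ such that, for all large admissible $\lambda$, the event
\begin{equation}
 \bigl|\{v:|v-h_{1000\lambda}(0)|\le1,\ \textnormal{(a)--(d) hold}\}\bigr|
 \ge c_\epsilon
 \label{eq:prepared}
\end{equation}
has probability at least $c_\epsilon$.
\end{lemma}

\begin{proof}
Take $R=1000\lambda$, and let $v$ be uniform on $[-1,1]$.  Let $g$ be a smooth
function, scaled with $\lambda$, that equals $-M$ within $12\lambda$ of
$[0,400\lambda]$ and $M$ within $\lambda$ of $[-300\lambda,-15\lambda]$.  For
large $M$, Lemma~\ref{lem:uniform}(i) shows that $\omega+g$ satisfies (a) and
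(b), for every $\alpha$, with probability at least $0.9$.

By Lemma~\ref{lem:number} and \eqref{eq:cm-root}, there is $N\ge49$ such that
$\omega+g$ has $\mathsf N_v(100\lambda)\le N$ with probability at least $0.9$.
On this event the decreasing family $K_\alpha$ changes at most $N$ times.  So
(c) holds with $\theta=50/(N+1)$ for one of the values $\alpha=200+i\theta$,
$0\le i\le N$.  Pass to a sequence of scales along which one value of $\alpha$
has probability bounded below.  By \eqref{eq:cm-root}, conditions (a)--(c)
then hold for $\omega$ itself with probability at least $c$.

Apply Lemma~\ref{lem:moments} with $S=\{|y|\ge\alpha\lambda\}$, $z=0$ and
$d=10\lambda$.  It shows that $|Y|$ has bounded expectation on this event.
The laws of $Y$ restricted to the event are thus tight measures of mass at
least $c$.  Pass to a weakly convergent subsequence, and choose $u$ in the
support of the limit.  For every $\epsilon$, conditions (a)--(d) then have
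probability bounded below.  Fubini's theorem gives \eqref{eq:prepared}.
\end{proof}

Fix these $u,\alpha,\theta$, and fix $\epsilon>0$.  The event
\eqref{eq:prepared} is a shape event of $B(0,1001\lambda)$.  When it holds in
coordinates centered at $y$, we call $y$ \emph{prepared}.

We say that there is a \emph{pattern} of scale $\lambda$ at $y$ if (b) and (d)
hold around $y$.  This depends only on $\omega$ in $B(y,\alpha\lambda+1)$.  We
use only centers at distance at least $d/2$ from $S\cup V^c$.  For large $R$
they satisfy $\cC\cap\overline B(y,100\lambda)\subset K_\alpha$.  The pattern
is \emph{attached} if $K_\alpha\subset\cC$, and a path \emph{visits} it by
entering $\overline B(y,\lambda)$.

\subsection{Inserting a pattern}

Given scales $\lambda_1>\dots>\lambda_k$ and locally finite sets of centers
$\mathcal Y_j$, let $T$ be the first time at which $W$ visits an attached
pattern of some scale $\lambda_j$ centered in $\mathcal Y_j$.

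\begin{lemma}
\label{lem:insertion}
There are $k$ and $\Lambda\ge30$, depending only on $\epsilon$ and $d/R$, with
the following property.  For admissible scales with $\lambda_k\ge\Lambda$ and
$\lambda_j\ge\Lambda\lambda_{j+1}$, there are deterministic sets
$\mathcal Y_j$ such that, for all large $R$,
\begin{equation}
 \PP\bigl(\dist(z,\cC)>\Lambda\lambda_1,\ \tau<\sigma,\ T\ge\tau\bigr)
 \le\epsilon.
 \label{eq:insertion}
\end{equation}
\end{lemma}

\begin{proof}
Call this event $\mathcal B$.  We choose small constants $\delta$ and
$\vartheta$, then large constants $M$, $k$ and $\Lambda$, in this order.  Put
$s_j=\lambda_j/\vartheta$.  Let $E_j$ be the event that, before $\tau$, the
path $W$ visits an attached pattern of scale $\lambda_j$ whose center lies in
$\mathcal Y_j$ and is at distance at least $s_j$ from $W_\tau$.  We shall
prove, for every $j$,
\begin{equation}
 \PP(\mathcal B)\le\frac\epsilon2
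   +C_\epsilon\,\PP\Bigl(E_j\setminus\bigcup_{i<j}E_i\Bigr).
 \label{eq:insertion-goal}
\end{equation}
The events on the right are disjoint, so averaging over $j$ proves the lemma
with $k\ge2C_\epsilon/\epsilon$.  Fix $j$, and write $\lambda=\lambda_j$ and
$s=s_j$.

\smallskip\noindent\emph{Step 1: the centers.}
Around each $x\in s\Z^2$, draw circles with radii in $[2s,3s]$, spaced
$3\delta s$ apart.  On each circle place equally spaced points $e$, at most
$\delta^2s/10$ apart.  For each $e$, take a maximal row of disjoint discs
$B(y,1001\lambda)$ with
\[
 y\in[x,e],\qquad \delta^2s/10\le|y-e|\le\delta^2s/5.
\]
Around $y$, use coordinates in which $x$ lies on the positive axis.  The whole
arrangement is a translate and dilate of one fixed finite figure.  Let
$\mathcal Y_j$ consist of all these centers.

\smallskip\noindent\emph{Step 2: a disc that is not pivotal.}
Let $\Phi_x$ be the indicator of the following three conditions.
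\begin{enumerate}
\item $W$ enters $\overline B(x,s)$ before $\tau\wedge\sigma$.
\item $\cC$ meets $\overline B(x,10s)$.
\item Up to that entrance, $W$ has visited no attached pattern of a scale
$\lambda_i$, $i<j$, centered in $\mathcal Y_i\setminus B(x,s_i/2)$.
\end{enumerate}
On $\mathcal B$, the point $x\in s\Z^2$ nearest to $W_\tau$ has $\Phi_x=1$.  A
positive shift supported in $B(x,9s)$ enlarges $\cC$.  It affects neither (ii)
nor the existence of the patterns in (iii).  Thus $\Phi_x$ is nonincreasing
under such shifts.

Apply Lemma~\ref{lem:pivotal} with $f=\chi_{x,s}$.  Since
$\Phi_x\le\one\{x\in\mathcal X_s\}$, the bound \eqref{eq:rooted} for the
events $\{|\ip hf|>y\}$ gives
\[
 \sum_x\EE\Sigma(\Phi_x)\le C\log(1/\delta).
\]
Together with \eqref{eq:cover} and \eqref{eq:rooted}, this allows us to fix
$\delta$ so that, outside a part of $\mathcal B$ of probability $\epsilon/4$,
the nearest point $x$ satisfies $\Cover(x,s,\delta)$ and
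$\Sigma(\Phi_x)<1/(4\delta)$.

For each circle of Step 1, let $\cC^{\rm out}$ be the cluster computed outside
the open disc that the circle bounds.  It touches the circle at some point
$w$.  There is a good pair $(y_0,\ell)$ with
$B(w,\delta^2s)\subset B(y_0,\ell)$, and different circles give different
pairs.  There are more than $1/(4\delta)$ circles, so one of them satisfies
$\Phi_x(\omega^{y_0,\ell})=1$.  Fix this circle and its point $w$.

The high circuit of $(y_0,\ell)$ belongs to the cluster $\cC^+$ of
$\omega^{y_0,\ell}$.  Consider any smooth shift of $\omega$ that is supported
in $B(x,9s)$ and is nonpositive outside $B(w,\delta^2s)$.  The new cluster
lies in the union of $\cC^+$ and the inside of this circuit.  Therefore
\begin{equation}
 \text{conditions (i) and (iii) hold after every such shift.}
 \label{eq:safe}
\end{equation}

\smallskip\noindent\emph{Step 3: the modification.}
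For each center $y$, with its point $e$, define three smooth functions with
values in $[0,1]$.  The first, $g^0$, equals $1$ on $B(y,1001\lambda)$ and
vanishes outside $B(y,2000\lambda)$.  Let $P$ be the continuum formed by
\begin{itemize}
\item the part of $\partial B(y,(\alpha+\theta/2)\lambda)$ at distance at
least $9\lambda$ from the positive axis;
\item the segment of the negative axis from this arc to $e$;
\item the arc of the circle through $e$ that lies within $\delta^2s/10$ of $e$.
\end{itemize}
The second function, $g^+$, equals $1$ within $\theta\lambda/4$ of $P$ and
vanishes beyond distance $\theta\lambda/3$.  The third, $g^-$, equals $1$
within $8\lambda$ of $\overline B(x,s)\cup[320\lambda,x]$ and vanishes beyond
distance $9\lambda$.

By Lemmas~\ref{lem:independence} and \ref{lem:prepared}, the probability that
some row has no prepared center tends to zero with $\vartheta$.  Using
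\eqref{eq:rooted}, choose $\vartheta$ and then $M\ge1$ so that the following
hold at $x$, outside another part of $\mathcal B$ of probability $\epsilon/4$:
\begin{itemize}
\item every row has a prepared center;
\item $\Net(x,s,\theta\vartheta/8,M)$ occurs;
\item for all centers, $|h_{1000\lambda}(y)-h_s(x)|$, $|\ip h{g^0}|$ and
$|\ip h{g^\pm}|$ are at most $M$.
\end{itemize}
Then $|v-h_s(x)|\le M$.  Indeed, $\cC$ crosses a low curve.  Also, a high
chain along $\partial B(x,5s)$ cannot be occupied, since it would belong to
$\cC$ and would have been hit by $W$.

Take $e$ within $\delta^2s/10$ of $w$ on the chosen circle, and a prepared
center $y$ in its row.  There is a set of $b\in[-3M,3M]$, of measure at least
$c_\epsilon$, such that $\omega+b$ satisfies (a)--(d) at $y$ and level $v$.
For such $b$, put
\[
 \omega'=\omega+bg^0+5M(g^+-g^-).
\]
We claim that $\omega'$ belongs to the event $\mathcal W(x,y)$ defined by the
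following properties.
\begin{enumerate}[label=\textnormal{(\arabic*)}]
\item Conditions (i) and (iii) hold.
\item There is an attached pattern of scale $\lambda$ at $y$.
\item The cluster avoids the $6\lambda$-neighborhood of
$\overline B(x,s)\cup[x,y]$.
\end{enumerate}

Property (1) is \eqref{eq:safe}.  In $B(y,\alpha\lambda+1)$ we have
$\omega'=\omega+b$, so there is a pattern at $y$.  The high chain along $P$ is
occupied in $\omega'$.  It meets $\cC^{\rm out}$ because $w\in P$, and
$\cC^{\rm out}$ stays occupied because $g^0$ and $g^-$ vanish near it.  By
(c), each point of $K_\alpha$ is joined to
$\partial B(y,(\alpha+\theta)\lambda)$ by a continuum in that disc which is
occupied in $\omega+b$, and hence in $\omega'$.  By (a), this continuum meets
the first arc of $P$, and therefore the chain.  This proves (2).

Within $8\lambda$ of $[0,400\lambda]$, the occupied set of $\omega'$ is
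contained in that of $\omega+b$.  Condition (a) thus gives (3) along this
segment.  Along the rest of the set in (3), the low curves are vacant in
$\omega'$.  This proves the claim.

\smallskip\noindent\emph{Step 4: counting.}
Let $\mathcal B_x$ be the part of $\mathcal B$ on which the nearest point is
$x$ and no exceptional event occurs.  Sum over the boundedly many centers,
integrate over $b$, and apply \eqref{eq:cm-linear}.  This gives
\[
 \PP(\mathcal B_x)\le C_\epsilon\sum_y\PP(\mathcal W(x,y)).
\]
The event $\mathcal W(x,y)$ involves $W$ only up to its entrance into
$\overline B(x,s)$.  With conditional probability at least $1/C_\epsilon$, the
path then stays in $B(x,7s)$ and does the following.  It first stays within
$3\lambda$ of $\overline B(x,s)\cup[x,y]$, visits the pattern, and returns to
$B(x,s/2)$.  It then keeps distance at least $s$ from $y$ and makes a loop
around $x$ in $\Ann(x;5s,6s)$.

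By (3), the time $\tau$ does not occur in the first stage.  By (2), it occurs
in the second.  Hence $E_j$ holds and $|W_\tau-x|\le7s$.  A pattern realizing
$E_i$ with $i<j$ would be centered outside $B(x,s_i/2)$.  It would have been
visited before the entrance, contrary to (iii).  Thus
\[
 \PP(\mathcal B_x)\le C_\epsilon\,
 \PP\Bigl(E_j\setminus\bigcup_{i<j}E_i,\ |W_\tau-x|\le7s\Bigr).
\]
Summing over $x\in s\Z^2$ gives \eqref{eq:insertion-goal}.
\end{proof}

\subsection{Final proof of Theorem~\ref{thm:height}}

Take $u$ from Lemma~\ref{lem:prepared}, and fix a small $\epsilon>0$.  Let
$\cG$ be the filtration of $W$, enlarged by $\omega$ and $\rho$.  Let $\cM$ be
the martingale of conditional expectations of $\xi$.  By
Lemma~\ref{lem:moments}, $\EE\xi^2\le C$.

Choose $m=\lceil\epsilon^{-2}\rceil$ lists of scales as in
Lemma~\ref{lem:insertion}, and numbers $\zeta_0>\dots>\zeta_m>3$, such that
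every scale $\lambda$ of the $i$th list satisfies
\[
 \epsilon^{-4}\zeta_i\le\lambda\le\zeta_{i-1}/\Lambda.
\]
None of these depends on $R$.  By orthogonality of martingale increments,
there is an index $i$, possibly depending on $R$, for which
\begin{equation}
 \bigl\|\cM_{\tau_{\zeta_i}}-\cM_{\tau_{\zeta_{i-1}}}\bigr\|_2\le C\epsilon.
 \label{eq:flat}
\end{equation}
Put $\tau'=\tau_{\zeta_i}$.  Let $T$ be the visiting time for the $i$th list,
and let $y$ and $\lambda$ be the center and scale of the visited pattern.  By
(b), $9\lambda\le\dist(W_T,\cC)\le21\lambda$.  In particular
$T\ge\tau_{\zeta_{i-1}}$.

Let $\mathcal E\in\cG_T$ be the event that $T<\tau'\wedge\sigma$ and that
$B(y,100\lambda)$ is at distance more than $\rho$ from $S\cup V^c$.  For large
$R$,
\begin{equation}
 \PP(\{\tau<\sigma\}\setminus\mathcal E)\le C\epsilon.
 \label{eq:visited}
\end{equation}
Indeed, Lemmas~\ref{lem:insertion} and \ref{lem:uniform}(iii) control
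$T\ge\tau$, and the Beurling estimate controls $\tau'\le T<\tau$.  Since $T$
does not depend on $\rho$, the last requirement fails on $\{T<\sigma\}$ with
probability $O(\zeta_0/d)$.

On $\mathcal E$, let $T_1$ be the first exit from $B(y,5\lambda)$ after $T$,
so that $T_1<\tau'$.  Let $\varpi\le2$ be the ratio of the uniform density on
$\partial B(y,5\lambda)$ to the exit density from $W_T$, evaluated at
$W_{T_1}$.  Define
\[
 J=\varpi\,\psi_0\Bigl(\max_{[T_1,\tau]}|W-y|/\lambda\Bigr),
\]
and let $J'$ be the same expression with $\tau'$ in place of $\tau$.  The
weight $\varpi$ gives the path after $T_1$ the law it would have if started
from $y$.  Since the pattern is attached, \eqref{eq:local-value} gives
\begin{equation}
 \EE[J\mid\cG_T]=\mathrm E_0\psi\ge c,\qquad
 \bigl|\EE[\xi J\mid\cG_T]\bigr|=|Y-u|\,\mathrm E_0\psi\le\epsilon.
 \label{eq:pinned}
\end{equation}

The variable $J'$ is $\cG_{\tau'}$-measurable, and the Beurling estimate gives
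$\|(J-J')\one_{\mathcal E}\|_2\le C\epsilon$.  On $\mathcal E$,
\[
 \EE[(\xi-\cM_T)J\mid\cG_T]
 =\EE[(\xi-\cM_T)(J-J')\mid\cG_T]+\EE[(\cM_{\tau'}-\cM_T)J'\mid\cG_T].
\]
Both terms have $L^1$ norm at most $C\epsilon$ on $\mathcal E$, the second by
\eqref{eq:flat}.  Comparison with \eqref{eq:pinned} yields
$\EE[|\cM_T|;\mathcal E]\le C\epsilon$.  Finally, by \eqref{eq:visited},
\[
 \EE|\cM_0|\le\EE[|\cM_T|;\mathcal E]+\EE[|\xi|;\mathcal E^c]
 \le C\sqrt\epsilon.
\]
The constant does not depend on $\epsilon$, and
$\EE[\xi\mid\omega]=\EE[\cM_0\mid\omega]$.  This proves
\eqref{eq:main-height}.

\section{The scaling limit}
\label{sec:limit}

We return to macroscopic units.  Thus $h$ is a zero-boundary GFF in $U$, the
occupied discs have radius $r/2$, and $h_1,\tau_3$ become $h_r,\tau_{3r}$.
Lemma~\ref{lem:comparison}(ii) transfers the preceding estimates to compact
subsets of $U$, also after a smooth shift.  This includes the $L^1$ statement
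\eqref{eq:main-height}, because $\xi$ has bounded moments of every order.

\subsection{The cluster of a boundary layer}

Put $S_\eta=\{y:\dist(y,U^c)\le\eta\}$, which is connected.  Let $\cC_\eta$ be
its cluster at level $v=-u-a$, where $a\ge0$.

\begin{proposition}
\label{prop:layer}
As $r\to0$ and then $\eta\to0$, $\cC_\eta\cap\overline U\to\FPS_{-a}$ in
probability for the Hausdorff distance.
\end{proposition}

\begin{proof}
We first hide the seed from the Brownian motion.  Let $g\ge0$ be smooth,
compactly supported in the interior of $U\cap S_\eta$, and equal to $M$ on
$S_{3\eta/4}\setminus S_{\eta/4}$.  Let $\cC$ be the cluster of $S_{\eta/2}$
in $\omega+g$.  For small $r$, $\cC_{\eta/2}\subset\cC\subset\cC_\eta$, so it
suffices to prove convergence of $\cC$.  We take limits in the order $r\to0$,
$M\to\infty$, $\eta\to0$.  Let $A_r$ be the closed $r$-neighborhood of $\cC$,
and let $H$ be the conditional mean of $h$ outside it.

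\smallskip\noindent\emph{Step 1: an upper bound.}
With probability tending to one, the high chains in
$S_{0.7\eta}\setminus S_{\eta/2}$ are occupied in $\omega+g$.  Every path from
outside $S_\eta$ then meets $\cC$ before reaching $S_{0.6\eta}$.  For
$d=\eta/20$, this makes $\tau<\sigma$ certain given $\cC$.  Apply
\eqref{eq:stopping} and Theorem~\ref{thm:height} to $\omega+g$.  Since
$g\ge0$ and $v+u=-a$, we obtain for each $w\in U$
\begin{equation}
 (H(w)+a)_+\longrightarrow0\quad\text{in probability}.
 \label{eq:upper}
\end{equation}

\smallskip\noindent\emph{Step 2: the boundary contribution.}
Let $G_U$ be the Green function, and put
\[
 \Delta(w)=\log\frac{\CR(w,U)}{\CR(w,U\setminus A_r)}.
\]
This is the mean of $G_U(w,\cdot)$ at the point where a Brownian motion from
$w$ hits $A_r$.  Computing an exponential moment of a small circle average by
conditioning on $\cF$ gives
$\EE[e^{-\kappa H(w)-\kappa^2\Delta(w)/2};w\notin A_r]\le1$ for every
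$\kappa$.  Hence
\begin{equation}
 \PP\bigl(H(w)\le-\epsilon,\ \Delta(w)\le\delta\bigr)
 \le e^{-\epsilon^2/2\delta}.
 \label{eq:short-time}
\end{equation}

Fix $z\in U$ and $\delta>0$.  For a large $K$, let $\sigma_k$ be the time
$\sigma$ with $d=K^{-k}$, and put $w_k=W_{\sigma_k}$ for $k\le m$.  We may
assume $\eta<K^{-m-1}$.  On $\{\sigma_k<\tau,\ \Delta(w_k)>\delta\}$, the
conditional probability of $\tau\le\sigma_{k+1}$ is at least $c\delta$.  This
is clear if $A_r$ comes within $\dist(w_k,\partial U)/2$ of $w_k$.  Otherwise
$G_U(w_k,\cdot)\le C$ on $A_r$, while $G_U(w_k,w_{k+1})\le CK^{-1/2}$ by the
Beurling estimate.  Superharmonicity then bounds $\Delta(w_k)$ by $CK^{-1/2}$
plus $C$ times that conditional probability, and we choose $K$ accordingly.

The events $\{\sigma_k<\tau\le\sigma_{k+1}\}$ are disjoint.  Some $k\le m$
therefore satisfies
\begin{equation}
 \PP(\sigma_k<\tau,\ \Delta(w_k)>\delta)\le\frac C{\delta m}.
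 \label{eq:quiet-scale}
\end{equation}
On $\{\tau>0\}$, identity \eqref{eq:stopping} reads
\[
 H(z)+a=\EE[\xi\mid\cF]+\EE[(H(w_k)+a)\one\{\sigma_k<\tau\}\mid\cF].
\]
The first term tends to zero in $L^1$ as $r\to0$.  The integrand of the second
is bounded in $L^2$, uniformly in all parameters, by Lemma~\ref{lem:exit} and
Koebe's theorem.  Since $w_k$ is independent of $\omega$, its positive part
tends to zero by \eqref{eq:upper}.  Its negative part is at most that of
$H(w_k)$, which is controlled by \eqref{eq:short-time} and
\eqref{eq:quiet-scale}.  Letting $m\to\infty$ and then $\delta\to0$, we obtain
\begin{equation}
 \EE[\,|H(z)+a|;\ \tau>0]\longrightarrow0.
 \label{eq:constant}
\end{equation}
By dominated convergence, this also holds after integration over $z$ in a
compact set.

\smallskip\noindent\emph{Step 3: identification.}
On $\{\tau=0\}$, an event of vanishing probability, $h_r(z)\ge v-\Xi_z$.
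Together with \eqref{eq:constant}, this shows that for every test function
$f\ge0$ the negative part of $\EE[(h+a,f)\mid\cF]$ tends to zero in $L^1$.

Take a subsequential limit $(h,A,h_A)$ in law of
$(h,A_r\cap\overline U,\EE[h\mid\cF])$.  All these sets are connected to the
boundary, so the Green functions of their complements converge by the Beurling
estimate.  Hence $A$ is local, with conditional mean $h_A$.  We have shown
that $h_A+a$ is nonnegative and vanishes off $A$.  By
Proposition~\ref{prop:fps}, $A=\FPS_{-a}$.  The limit is a function of $h$, so
the convergence holds in probability.
\end{proof}

\subsection{Mass-typical vertices}

Call $x$ \emph{rooted at scale $s$} if $B(x,r)$ is occupied and is joined,
within $\cO_v\cap B(x,3s)$, to an occupied circuit in $\Ann(x;s,2s)$.

\begin{lemma}
\label{lem:typical}
Fix $v$, and sample $x$ from $\mu_h/\mu_h(U)$.  As $r\to0$ and then
$k\to\infty$, the probability that $x$ is rooted at scale $2^{-k}$ tends to
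one.
\end{lemma}

\begin{proof}
By absolute continuity we may weight the law by $\mu_h(U)$.  Given $x$, the
field is then a zero-boundary GFF $h'$ plus $\gamma G_U(x,\cdot)$ \cite{DS}.
Let $s=2^{-i}\ge100r$, with $i\ge k$.  Except with probability $Ci^{-4}$, we
have $|h'_s(x)|\le\gamma i/10$, and the configuration of $h'$ satisfies
$\Net(x,s,1/20,\gamma i/10)$.  The shift is at least $\gamma(i\log2-C)$ on
$B(x,3s)$.  For large $k$, all high curves of scale $s$ in this disc are
therefore occupied.

At each scale take a high chain along the circle of radius $1.5s$ and one of
its diameters.  Successive chains meet, and each contains a circuit in
$\Ann(x;s,2s)$.  By \eqref{eq:noise}, the whole disc $B(x,1000r)$ is occupied
with probability tending to one.  The failure probabilities are summable in
$i$.
\end{proof}

\subsection{Final proof of Theorem~\ref{thm:transition}}

Put $t_c=e^{\gamma u}$.  For $t\ge t_c$, the level $v=-\gamma^{-1}\log t$
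equals $-u-a$.  The set $\mathcal V_{n,\eta}$ lies between the vertex sets of
$\cC_{\eta/2}$ and $\cC_\eta$, so Proposition~\ref{prop:layer} gives the
Hausdorff convergence.

Sample $x$ as in Lemma~\ref{lem:typical}.  If $x\notin\FPS_{-a}$, then
$x\notin\cC_\eta$ with probability tending to one.  If $x\in\FPS_{-a}$, the
cluster enters the circuit to which $x$ is joined, and so contains $x$.
Adding a vertex at a rooted point does not change the occupied set.  By
Mecke's formula, $\mathcal V_{n,\eta}$ and the set of vertices in $\FPS_{-a}$
therefore differ by $o(n)$ elements in probability.  The Poisson law of large
numbers completes the proof of \eqref{eq:main-fps}.  The case $t<t_c$ follows
from $t=t_c$ by monotonicity.

Since $N_n/n$ converges in $L^1$, the expectations converge too.  Let $T_a$ be
the Brownian hitting time of $-a$, so that
$\EE e^{-\nu T_a}=e^{-\gamma a}$.  Conditioning on $\FPS_{-a}$ as in
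\cite{APS}, and using Proposition~\ref{prop:fps}, we find
\[
 \EE\mu_h(U\setminus\FPS_{-a})
 =\int_Ue^{-\gamma a}\,\EE\CR(x,U\setminus\FPS_{-a})^\nu\dd x
 =e^{-2\gamma a}\int_U\CR(x,U)^\nu\dd x.
\]
The last integral equals $\EE N_n/n$, and
$e^{-2\gamma a}=\min\{1,t_c^2/t^2\}$.  This proves \eqref{eq:main-theta}.

\subsection{Distinct clusters do not touch}

From now on $v=-u$.  Sample $x$ and $y$ independently from $\mu_h/\mu_h(U)$.
Let $\cP_r$ be the family of all occupied continua.  It is a point of the
compact space of closed families of compact subsets of a fixed large disc.

Every sequence $r\to0$ has a subsequence along which the following converge
jointly in law:
\begin{itemize}
\item $h$, $x$, $y$ and $\cP_r$;
\item the cluster and its conditional mean, for every rational closed disc $S$
and every finite union $V\subset U$ of closed dyadic squares;
\item the crossing numbers of all rational annuli in $U$, which are tight by
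Lemma~\ref{lem:number};
\item the indicators that $x$ and $y$ are rooted at each dyadic scale.
\end{itemize}
Realize this convergence almost surely.  Write $\cP$ for the limit of $\cP_r$,
and $A=A(S,V)$ for the limit of a cluster.  As before, $A$ is local.

\begin{lemma}
\label{lem:touch}
Almost surely, for every rational disc $B(c,8s)\subset V\setminus S$, no
element of $\cP$ contained in $\overline B(c,2s)$ meets both $A$ and its
complement.
\end{lemma}

\begin{proof}
Fix $d\le\min\{s/3,\diam S\}$.  For starting points $z\in B(c,7s)$, put
\[
 \Psi(z)=\EE[\,|H(W_\sigma)|\one\{\sigma<\tau\}\mid\cF].
\]
Since $v+u=0$, identity \eqref{eq:stopping} and Theorem~\ref{thm:height} give
$|H(z)|\le\Psi(z)+o(1)$ in probability.  The function $\Psi$ vanishes within
$3r$ of the cluster and is harmonic elsewhere, so it is subharmonic.  Its mean
is bounded by Lemma~\ref{lem:exit}.  Its supremum over $B(c,6s)$ is therefore
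tight.  The Beurling estimate now gives, in the limit,
\[
 |h_A|\le C'\dist(\cdot,A)^{1/2}\quad\text{on }B(c,5s)\setminus A,
\]
with a finite random $C'$.

Let $O$ be a component of $B(c,4s)\setminus A$.  It is simply connected,
because $A$ is connected and leaves the disc.  Given $(A,h_A)$, the field in
$O$ is a zero-boundary GFF plus an independent harmonic function that vanishes
on $\partial O\cap B(c,4s)$.  By the Caccioppoli inequality, this function has
finite energy after multiplication by a cutoff supported in $B(c,4s)$.  The
conditional law of the field in $O\cap B(c,3s)$ is thus absolutely continuous
with respect to that of a zero-boundary GFF in $O$.

Apply Proposition~\ref{prop:layer} in $O$, with $a=0$.  The probability that
an occupied path in $B(c,5s/2)$ joins a given compact subset of $O$ to the
$\eta$-neighborhood of $\partial O$ tends to zero as $r\to0$ and then
$\eta\to0$.  Absolute continuity preserves this conclusion.  For fixed $\eta$
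the event is determined in a compact subset of $O$.  There, the conditional
laws of the field given $\cF$ converge in total variation to the limiting one,
since their harmonic parts converge.  An element of $\cP$ meeting both $O$ and
$A$ would supply such paths for every $\eta$.
\end{proof}

\subsection{Final proof of Theorem~\ref{thm:components}}

We first treat $X=h|_D$ and $t=t_c$.  By Proposition~\ref{prop:cle}(iv), the
point $x$ lies in a positive cluster $\cK$, strictly inside its outer loop
$\mathcal L$.

\smallskip\noindent\emph{Step 1: an element of $\cP$ that meets $\cK$ lies in
$\cK$.}
Let $O$ be a domain in which the field is conditionally a zero-boundary GFF.
By Proposition~\ref{prop:layer} with $a=0$, no element of $\cP$ meets both $O$
and its complement.  This applies to $U$ and to the interiors of all loops of
label $0$.  By Proposition~\ref{prop:cle}(iii), it also applies to the domains
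obtained from these by removing a slit and its loops.  We use a countable
dense family of slits, chosen in conformal coordinates.

An element meeting $\cK$ therefore avoids the holes of $\cK$, and stays inside
the parent of $\mathcal L$.  Suppose it contains a point $w$ outside
$\mathcal L$.  Choose a slit in the parent domain that reaches the inside of
$\mathcal L$.  Let it avoid $w$, and also the closed region containing $w$
that is bounded by a loop of the same generation, if there is one.  By local
finiteness, $w$ lies in one of the remaining domains.  That domain is disjoint
from $\cK$, which is a contradiction.

\smallskip\noindent\emph{Step 2: following a continuum.}
Suppose $x$ is rooted at a small scale $s$.  Let $S\subset B(x,s/4)$ be a
rational disc around $x$, and let $V\supset B(x,3s)$.  Outside $B(x,3s)$, the
cluster of $S$ agrees with the component of $x$ in $\cO_v\cap V$.  Let
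$\Gamma\ni x$ be a continuum in the interior of $V$.  Assume that, for some
$\delta>0$, each point of $\Gamma$ lies in an element of $\cP$ of diameter at
least $\delta$.  We claim that
\begin{equation}
 \Gamma\setminus B(x,3s)\subset A(S,V).
 \label{eq:follow}
\end{equation}

Let $\Gamma'$ be a component of $\Gamma\setminus B(x,s/2)$ that leaves
$B(x,3s)$.  It meets the occupied circuits around $x$, so it meets $A$.  If
$\Gamma'\not\subset A$, there are points $w_i\in\Gamma'\setminus A$ converging
to some $w\in\Gamma'\cap A$.  Choose a rational disc $B(c,s')\ni w$ with
$8s'<\delta$ and $B(c,8s')\subset V\setminus S$.  The number of components
crossing $\Ann(c;s',2s')$ stays bounded.  Hence finitely many elements of
$\cP$ contained in $\overline B(c,2s')$ cover all but finitely many $w_i$.
One of them contains infinitely many $w_i$, and therefore $w$.  This
contradicts Lemma~\ref{lem:touch} and proves \eqref{eq:follow}.

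\smallskip\noindent\emph{Step 3: continua in $\cK$.}
Apply Proposition~\ref{prop:layer} inside $\mathcal L$, with $a=\pi$.  By
Proposition~\ref{prop:cle}(ii), every point of $\cK$ lies in an element of
$\cP$ that reaches $\mathcal L$.  Thus Step 2 applies to every continuum
through $x$ in $\cK\setminus\mathcal L$.

Each point of $\cK\setminus\mathcal L$ lies on such a continuum: join it to
$x$ by a path inside $\mathcal L$, and replace the parts of the path in holes
by the boundaries of those holes.  Since no hole touches $\mathcal L$, the set
$\cK\setminus\mathcal L$ is dense in $\cK$.  Taking $V$ to be a neighborhood
of $\cK$, we conclude that $\cK\setminus\overline B(x,3s)$ lies in the limit
of a single occupied component.  The hypothesis of Step 2 therefore holds for
every continuum through $x$ in $\cK$.

Suppose now that $x\sim_hy$.  Apply \eqref{eq:follow} to a continuum joining
them, with $V\subset D$.  The component of $x$ enters the circuit to which $y$
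is joined, so $x$ and $y$ are connected by vertices of $D$.  By
Lemma~\ref{lem:typical}, the assumption that both are rooted costs an
arbitrarily small probability.  Conversely, write $x\approx y$ if they lie on
a continuum in $\cK\cap\overline D$.  By Step 1, connection in $D$ along a
subsequence implies $x\approx y$.  Since the original sequence was arbitrary,
with probability tending to one
\begin{equation}
 x\sim_hy\quad\Longrightarrow\quad x\text{ and }y\text{ are connected in }D
 \quad\Longrightarrow\quad x\approx y.
 \label{eq:sandwich}
\end{equation}

\smallskip\noindent\emph{Step 4: the boundary of the square.}
The same argument applies to every concentric dilate of $D$ that is compactly
contained in $U$.  The relation $\approx$ for one square is contained in the
relation $\sim_h$ for any larger one.  So the two agree almost surely for all
but countably many sizes.

For such a size, \eqref{eq:sandwich} shows that the indicator of the relation
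is the limit in probability of the conditional connection probability given
$(h,x,y)$.  That probability involves only the field in the square.  The
restricted laws of $h$ for different domains $U$ are equivalent, so the limit
does not depend on $U$.

For an arbitrary square, $\sim_h$ is the union of these relations over smaller
squares, and $\approx$ is their intersection over larger ones.  Whether the
two agree almost surely is therefore independent of $U$.  By scaling, it is
independent of the size of the square as well.  Hence they agree for $D$.
This proves (i), and Mecke's formula gives (ii) for $X=h|_D$ and $t=t_c$.

\smallskip\noindent\emph{Step 5: general fields and component sizes.}
The network of $X$ with intensity $n$ is the network of $X+b$ with intensity
$nt_c/t$, and the latter has parameter $t_c$.  The law of $X+b$ is absolutely
continuous with respect to that of $h|_D$.  Convergence in probability is
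preserved, which proves (ii) in general.

By Proposition~\ref{prop:cle}(iv), a typical point of $D$ is surrounded by a
loop in $D$ after which all labels around it are positive.  The part of its
positive cluster enclosed by that loop is a continuum.  There are countably
many loops, so countably many classes carry all the mass.  This gives
$\sum_im_i=\mu_X(D)$.

By (ii), each class of positive mass contains a vertex for which the two
relations disagree on only $o(n)$ other vertices.  The component of that
vertex and the class then differ by $o(n)$ vertices.  Apply this to finitely
many classes that carry almost all the mass, and use $N_n/n\to\mu_X(D)$.  This
proves \eqref{eq:main-sizes}.

\begin{proof}[Proof of Corollary~\ref{cor:threshold}]
By absolute continuity, take $X=h|_D$.  If $nr_n^{2+\nu}\to0$, then
$v\to+\infty$.  The low curves of Lemma~\ref{lem:uniform}(i) show that the
largest diameter of a component tends to zero in probability.  Since $\mu_h$
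has no atoms, $L_1/N_n\to0$.

If $nr_n^{2+\nu}\to\infty$, monotonicity allows us to assume $r_n\to0$.  Now
$v\to-\infty$, and Lemma~\ref{lem:typical} still applies by monotonicity.  For
two typical points of $D$, a high chain along the segment between them is
occupied with probability tending to one.  It meets the circuits to which the
points are joined.  Thus all but $o(n^2)$ pairs of vertices are connected, and
$L_1/N_n\to1$.
\end{proof}

\end{document}
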